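\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{ntt}[equation]{}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\quo}{/\!/}

\title{The structure of generically split motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
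Let $X$ be a smooth projective geometrically irreducible variety over a field of characteristic zero, and let $U$ be an indecomposable upper summand of its Chow motive modulo $p$ which splits over the function field of $X$. We attach to $U$ a Hopf algebra generalizing the $J$-invariant of a torsor. We prove that it has a canonical filtration whose $n$-th layer is generated over the Steenrod algebra in degree $(p^n-1)/(p-1)$, with the Steenrod operations given by a universal formula. Consequently, the Poincar\'e polynomial of $U$ is a product of factors $(t^{pd}-1)/(t^d-1)$, where each $d$ is a sum of distinct powers of $p$, and the multiplicities of the factors satisfy explicit inequalities. This extends the dimension theorem of Rost to motives of arbitrary rank.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of generically split motives}

A direct summand of the Chow motive of a variety is called generically split if it becomes a sum of Tate motives over the function field of that variety. Two families of such motives have been studied in depth.

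The first consists of the Rost motives of symbols, which enter the proof of the Bloch--Kato conjecture \cite{Vo11}. They have rank $p$ and dimension $p^n-1$. Rost discovered that the symbol is not needed to explain this dimension: a variety with a special correspondence and without zero-cycles of degree prime to $p$ has dimension $p^n-1$ for some $n$ (see \cite[Section~9]{Ro06} and \cite[Section~7]{GPS16}). For motives of rank two see also Izhboldin--Vishik \cite{IV00} and Semenov \cite{Se16}.

The second family comes from torsors. Let $E$ be a torsor under a split semisimple group $G$ with a Borel subgroup $B$. Extending work of Vishik on quadratic forms \cite{Vi05}, Petrov, Semenov and Zainoulline \cite{PSZ08} decomposed the motive of $E/B$ modulo $p$ into twists of one indecomposable motive $R_p(E)$. Its size is recorded by the $J$-invariant of $E$, which Petrov and Semenov \cite{PS21} interpreted as a quotient of the Hopf algebra $\CH^*(G)/p$. In this theory the Hopf algebra is supplied by the group. The degrees of its generators and the Steenrod operations come from case-by-case computations, such as the table of Kac \cite{Kac85}.

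\subsection{}\label{setup}

In this article we study generically split motives of any rank, without assuming that they come from a group or from a symbol.

Fix a prime $p$ and a field $F$ of characteristic zero, and write $\Ch^*=\CH^*/p$. Let $X$ be a smooth projective geometrically irreducible variety over $F$, and put $K=F(X)$. A \emph{generically split upper motive} on $X$ is an indecomposable Chow motive $U=(X,\pi)$ with coefficients in $\ff_p$ such that the projector $\pi$ has multiplicity $1$ and $U_K\simeq\bigoplus_i\ff_p\{d_i\}$. Its Poincar\'e polynomial is $P(U,t)=\sum_it^{d_i}$.

For every such motive

$\bullet$ we construct in Proposition~\ref{hopf} a Hopf algebra $H$ with Steenrod operations whose Poincar\'e polynomial is $P(U,t)$;

$\bullet$ we show in Corollary~\ref{onemodp} that the algebra $H$ is generated in degrees congruent to $1$ modulo $p$;

$\bullet$ we describe in Theorem~\ref{main}, our main result, the layers of a canonical filtration of $H$;

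$\bullet$ we deduce in Corollary~\ref{test} that zero-cycles of degree prime to $p$ on $X$ are detected by cycles of codimensions $(p^n-1)/(p-1)$.

\subsection{The structure theorem}

For a finite non-empty set $S$ of non-negative integers and for $n\ge0$ put
$$
d(S)=\sum_{s\in S}p^s,\qquad \nu_n=\frac{p^n-1}{p-1}.
$$
Write $S\to S'$ if $S'$ is obtained from $S$ by replacing an element $s$ with $s+1$, where $s+1\notin S$.

According to Theorem~\ref{main}, the $n$-th layer of $H$ is generated by families of primitive elements $e_S$ of degree $d(S)$, indexed by the sets with $n$ elements. The Steenrod operations act on each family as they act on the basis $\bigwedge_{s\in S}t^{p^s}$ of the $n$-th exterior power of the space of additive polynomials in a class $t$ of degree one. The numerical content of this description is the following.

\begin{thm}\label{poincare}
For every generically split upper motive $U$ there are non-negative integers $\mu(S)$, almost all zero, such that
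$$
P(U,t)=\prod_S\left(\frac{t^{p\,d(S)}-1}{t^{d(S)}-1}\right)^{\mu(S)}
$$
and $\mu(S)\ge\mu(S')$ whenever $S\to S'$.
\end{thm}

In rank $p$ this gives Rost's dimension $p^n-1$. For the motives $R_p(E)$ the conclusion can be checked against the known tables, and we obtain it without using the classification of simple groups. For instance, the degrees $3,5,6,9,10,12$ which occur for $\E_8$ at the prime $2$ correspond to the six two-element subsets of $\{0,1,2,3\}$.

We do not prove the converse statement that every function $\mu$ satisfying these inequalities comes from a motive.

\subsection{The method and its sources}

The coproduct and the Steenrod operations alone do not restrict the degrees: the algebra $\ff_p[e]/(e^p)$ with $e$ primitive carries both structures for any degree of $e$. We obtain an additional relation by lifting the coproduct formula to algebraic cobordism and dividing an operation by $p$. This divided operation is a variant of the Chow traces of Vishik's symmetric operations \cite{Vi16}. The main new step is to recognize the relation as a syzygy of a matrix of Frobenius twists. The syzygies of that matrix are generated by minors, and this produces the exterior powers.

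Several ideas come from topology. Evaluating a secondary operation against a primitive homology class with vanishing $p$-th power is a technique from the theory of finite $H$-spaces, developed by Browder, Zabrodsky, Kane and Lin \cite{Bw61,Za71,Kan76,Li76}. Corollary~\ref{onemodp} is an analogue of their results on even-dimensional generators. By Tamanoi \cite{Ta97}, the universal algebra generated by one family $(e_S)$ is the image of the Brown--Peterson cohomology of $K(\zz/p,n)$ in its cohomology modulo $p$. In this respect Theorem~\ref{main} resembles the splitting of Morava Hopf algebras by Hopkins, Ravenel and Wilson \cite{HRW98}. None of these topological theorems is used in our proofs.

\section{Background on operations and motives}

\begin{ntt}[Steenrod operations]
We use Milnor's description of the reduced powers \cite{Mi58}. For a commutative $\ff_p$-algebra $k$ let $\cM(k)$ be the monoid of series
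$a(t)=\sum_{i\ge0}a_it^{p^i}$, $a_i\in k$, under composition. We identify a series with its sequence of coefficients and put $a_i=0$ for $i<0$. Further, we put
$$
a'=\sum_{i\ge0}a_{i+1}t^{p^i},\qquad a^{[s]}=a(t)^{p^s}=\sum_ja_{j-s}^{p^s}t^{p^j}.
$$

An \emph{unstable algebra} is a non-negatively graded commutative $\ff_p$-algebra $A$ with a right action $w\mapsto w\cdot a$ of $\cM(k)$ on the $k$-algebra $A\otimes k$, functorial in $k$. We require that $ct$ act on $A^d$ as multiplication by $c^d$, and that $w\cdot t^p=w^p$ for $w\in A$. The series $t+t^p$ acts as the total reduced power $\sum_iP^i$.

When the $a_i$ are independent variables, we write
$$
w\cdot a=\sum_Rw_Ra^R,\qquad R=(r_0,r_1,\ldots),\quad a^R=\prod_ia_i^{r_i}.
$$
If $w\in A^d$ and $w_R\ne0$, then $\sum r_i=d$, and the degree of $w_R$ is the \emph{weight} $\sum r_ip^i$ of $a^R$. Since $a=a'\circ t^p$ for $a_0=0$, we have
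\begin{equation}\label{frob}
(w\cdot a)|_{a_0=0}=\sum_Rw_R^p\,(a')^R.
\end{equation}

For a smooth projective variety $Y$ the ring $\Ch^*(Y)$ is an unstable algebra, and pullbacks are equivariant \cite{Br03,Vo03}. Suppose that $a_0$ is invertible, and let $\td_a$ be the multiplicative characteristic class associated with the series $a(t)/t$. For a morphism $f\colon Z\to Y$ of smooth projective varieties one has the Riemann--Roch formula
\begin{equation}\label{RR}
f_*(w)\cdot a=f_*\big((w\cdot a)\,\td_a(f^*\cT_Y-\cT_Z)\big),
\end{equation}
where $\cT$ denotes the tangent bundle (see \cite{Me03,Pa04}).
\end{ntt}

\begin{ntt}[Algebraic cobordism]\label{cobordism}
Let $\Omega^*$ be the algebraic cobordism of Levine and Morel, and let $\alpha_{jk}\in\Omega^{1-j-k}(\Spec F)$, $j,k\ge1$, be the coefficients of its formal group law. The map $\Omega^*(Y)\to\Ch^*(Y)$, $x\mapsto\bar x$, is surjective, and its kernel is the ideal generated by $p$ and the $\alpha_{jk}$ \cite[Theorem~1.2.19]{LM07}.

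Put $\cO=\zz[a_0^{\pm1},a_1,a_2,\ldots]$. Lift the compositional inverse of the series $a$ from $\cO/p$ to a series $\ell(t)=\sum_i\ell_it^{p^i}$ over $\cO$ with $\ell_0=a_0^{-1}$. Let $\gamma\in\cO[[t]]$ be the inverse of $\ell$, so that $\gamma\equiv a$ modulo $p$. Specializing the total Landweber--Novikov operation \cite{LM07} and multiplying it by $a_0^d$ on $\Omega^d$, we get a ring homomorphism
$$
\Psi\colon\Omega^*(Y)\to\CH^*(Y)\otimes\cO,\qquad [f\colon Z\to Y]\mapsto f_*\td_\gamma(f^*\cT_Y-\cT_Z),
$$
which commutes with pullbacks. It sends the formal group law of $\Omega^*$ to $\gamma(\ell(u)+\ell(v))$. Formula~\eqref{RR} shows that
\begin{equation}\label{psimodp}
\Psi(x)\equiv\bar x\cdot a\pmod p.
\end{equation}
\end{ntt}

\begin{ntt}[Correspondences and nilpotence]\label{nilp}
We write cycles on products as functions of several variables. Substitution of variables means pullback, and $\int_y$ means pushforward along the factor with coordinate $y$. For example, the multiplicity of a correspondence $\alpha\in\Ch^{\dim X}(X^2)$ is $\int_y\alpha(x,y)\in\ff_p$. For $c\in\Ch^*(X^{k+1})$ we denote by $c^\circ\in\Ch^*(X_K^k)$ its restriction to the generic point of the first factor. The map $c\mapsto c^\circ$ is surjective.

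A cycle $\varepsilon(x;y,y')$ on $X^3$ can be viewed as a family of correspondences parametrized by $x$. If $\varepsilon^\circ=0$, then $\varepsilon$ is nilpotent for the fibrewise composition \cite[Section~3]{VZ08}. Applied to constant families, this shows that the kernel of $\End(U)\to\End(U_K)$ consists of nilpotent elements.
\end{ntt}

\section{Hopf-theoretic background}

\begin{ntt}[Finite Hopf algebras]\label{MM}
Our Hopf algebras are commutative, graded, connected and finite dimensional over $\ff_p$. Such an algebra $H$ is an \emph{unstable Hopf algebra} if it is an unstable algebra and its coproduct $\Delta$ is equivariant. We write $H^+$ for the augmentation ideal and put $\bar\Delta w=\Delta w-w\otimes1-1\otimes w$.

The following facts can be found in \cite[Sections~4 and~6]{MM65}. The algebra $H$ is free over each Hopf subalgebra $A$, so its Poincar\'e polynomial is the product of those of $A$ and of $H\quo A=H/A^+H$. A decomposable primitive element is a $p$-th power. Finally, suppose that $H$ is generated by a graded space $V$ of primitive elements which is closed under $p$-th powers. Then $H$ is the restricted enveloping algebra of $V$, and its Poincar\'e polynomial is
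\begin{equation}\label{PBW}
\prod_d\left(\frac{t^{pd}-1}{t^d-1}\right)^{\dim V^d}.
\end{equation}

A \emph{tangent vector} of $H$ is a homogeneous primitive element of the dual Hopf algebra $H^\vee$, that is, a homogeneous linear form vanishing on $1$ and on $(H^+)^2$. If $\xi$ is a tangent vector of degree $d$, then $\xi^p$ is a tangent vector of degree $pd$.
\end{ntt}

\begin{ntt}[Standard families]
The matrix $M(a)=(a_{j-s}^{p^s})_{s,j\ge0}$ has rows $a^{[0]},a^{[1]},\ldots$ and satisfies $M(a\circ b)=M(a)M(b)$. For sets $S,T$ with $n$ elements let $M_{S,T}(a)$ be its minor with rows $S$ and columns $T$. We abbreviate $M_{\{0,\ldots,n-1\},T}$ to $M_T$.

The polynomial $M_T(a)$ has degree $\nu_n$ and weight $d(T)$. It is non-zero. Indeed, its diagonal term is non-zero, and no terms cancel, because a monomial $\prod_{s<n}a_{k_s}^{p^s}$ determines the indices $k_s$. Since the weights $d(T)$ are distinct, the $M_T$ are linearly independent over $\ff_p$.
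\end{ntt}

\begin{dfn}
A \emph{standard family of level $n$} in an unstable algebra is a family of elements $e_S$ of degree $d(S)$, indexed by the sets with $n$ elements and almost all zero, such that
$$
e_S\cdot a=\sum_TM_{S,T}(a)\,e_T.
$$
\end{dfn}

Taking $a=t^p$ and $a=t+t^p$, we obtain
\begin{equation}\label{shift}
e_S^p=e_{S+1},\qquad P^{p^s}(e_S)=e_{S'}.
\end{equation}
Here $S+1=\{s+1\mid s\in S\}$, and $S\to S'$ is the replacement of $s$ with $s+1$.

\begin{lem}\label{family}
Let $e$ be an element of an unstable algebra such that $e\cdot a$ is a finite sum $\sum_{|S|=n}M_S(a)e_S$. Then $(e_S)$ is a standard family, and $e=e_{\{0,\ldots,n-1\}}$.
\end{lem}
\begin{proof}
By the Cauchy--Binet formula, the identity $(e\cdot a)\cdot b=e\cdot(a\circ b)$ reads
$$
\sum_SM_S(a)\,(e_S\cdot b)=\sum_{S,T}M_S(a)M_{S,T}(b)\,e_T.
$$
Compare the coefficients of $M_S(a)$. For the last claim take $a=t$.
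\end{proof}

\begin{lem}\label{syzygy}
Let $n\ge0$, and let $\Phi(b,a)=\sum_jb_j\Phi_j(a)$ be a polynomial over $\ff_p$ which is linear in $b$ and homogeneous of degree $m$ in $a$. Assume that $\Phi\ne0$ and that
$$
\Phi(a^{[i]},a)=0\quad\text{for }0\le i<n.
$$
Then $m\ge\nu_n$. If $m=\nu_n$, then $\Phi$ is an $\ff_p$-linear combination of the maximal minors of the matrix with rows $b,a^{[0]},\ldots,a^{[n-1]}$.
\end{lem}
\begin{proof}
For $n=0$ there is nothing to prove. Otherwise choose $k>n$ such that $\Phi$ involves only variables with indices less than $k$, and put $A=\ff_p[a_0,\ldots,a_{k-1}]$. The first $n$ rows and $k$ columns of $M(a)$ define a map $A^k\to A^n$, and $(\Phi_j)_j$ lies in its kernel.

Consider a geometric point whose first non-zero coordinate is $a_j$, with $j\le k-n$. At this point the columns $j,\ldots,j+n-1$ form an invertible triangular matrix. Hence the zero locus of the maximal minors is contained in $a_0=\dots=a_{k-n}=0$, and their ideal has grade at least $k-n+1$. Under this condition the Buchsbaum--Rim sequence
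$$
\textstyle\bigwedge^{n+1}A^k\to A^k\to A^n
$$
is exact \cite[Theorem~A2.10]{Ei95}. This means that $\Phi$ is an $A$-linear combination of the minors in the statement. These have degree $\nu_n$ in $a$, and both claims follow by taking the component of degree $m$.
\end{proof}

\section{The Hopf algebra of a generically split motive}

From now on $U=(X,\pi)$ is as in Subsection~\ref{setup}. Let $N$ be its rank and let $D$ be the degree of $P(U,t)$. We first spread out a splitting of $U_K$ over $X$.

\begin{lem}\label{frames}
There are cycles $\sigma_i\in\Ch^{d_i}(X^2)$ and $\tau_i\in\Ch^{\dim X-d_i}(X^2)$, $0\le i<N$, such that $\sigma_0=1$, $d_i>0$ for $i>0$, and
$$
\int_y\sigma_i(x;y)\tau_j(x;y)=\delta_{ij},\qquad \pi(y,y')=\sum_i\sigma_i(x;y)\tau_i(x;y').
$$
\end{lem}
\begin{proof}
Since $U_K$ is split, such cycles exist over the generic point of the first factor. As $\pi$ has multiplicity $1$ and $X_K$ is irreducible, exactly one $d_i$ is zero, and we can take $\sigma_0=1$. Lift the remaining cycles to $X^2$. Then replace $\sigma_i$ with $\int_{y'}\pi(y,y')\sigma_i(x;y')$ and $\tau_i$ with $\int_{y'}\tau_i(x;y')\pi(y',y)$.

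The matrix $(\int_y\sigma_i\tau_j)$ over $\Ch^*(X)$ is the identity modulo classes of positive codimension, so it is invertible. Multiplying the row $(\tau_j)$ by its inverse gives the first identity. The difference of the two sides of the second identity is now a fibrewise projector which vanishes at the generic point. It is zero by~\ref{nilp}.
\end{proof}

The splittings at two points are related by the matrix $g$ with entries
$$
g_{ij}(x,x')=\int_y\sigma_i(x;y)\tau_j(x';y)\in\Ch^{d_i-d_j}(X^2).
$$
Lemma~\ref{frames} implies that $g(x,x)=1$ and that
\begin{align}
g(x,x'')&=g(x,x')\,g(x',x''),\label{cocycle}\\
\sigma_i(x;y)&=\textstyle\sum_jg_{ij}(x,x')\,\sigma_j(x';y),\label{sigma}\\
\tau_j(x';y)&=\textstyle\sum_ig_{ij}(x,x')\,\tau_i(x;y).\label{tau}
\end{align}
In particular, $g_{ij}=\delta_{ij}$ if $d_i\le d_j$. Identity~\eqref{cocycle} takes the place of the cocycle condition in Rost's definition of a special correspondence.

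Choose $j$ with $d_j=D$. By~\eqref{tau} we have $\tau_j(x';y)=\tau_j(x;y)$. Setting $x=y$, we find that $\tau_j(x';y)=\eta(y)$ for a cycle $\eta\in\Ch_D(X)$ defined over $F$. It satisfies $\deg(\eta\,\sigma_j^\circ)=1$.

The next lemma is a standard argument for upper motives (cf.\ \cite{Ka13} and \cite[Section~3]{KM13}).

\begin{lem}\label{key}
Let $r\in\Ch^*(X)$ and $w\in\Ch^*(X_K)$ be homogeneous, with $\deg(rw)\ne0$. Then for every non-zero linear combination $\sigma$ of the $\sigma_i^\circ$ there is $w'\in\Ch^*(X_K)$ with $\deg(r\sigma w')\ne0$. In particular, $r$ has dimension at least $D$.
\end{lem}
\begin{proof}
Write $w=c^\circ$ with $c$ homogeneous. The correspondence $\alpha(x,y)=c(x,y)r(y)$ has non-zero multiplicity, and so has $\beta=\pi\circ\alpha\circ\pi$. The ring $\End(U_K)$ is finite, so a power of $\beta_K$ is a non-zero projector. By~\ref{nilp} it lifts to a projector in $\End(U)$. As $U$ is indecomposable, $\beta_K$ is invertible.

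Therefore $\pi^*\alpha^*(\sigma)\ne0$. In other words,
$$
\int_x\int_y\tau_i^\circ(x)\,c(x,y)\,r(y)\,\sigma(y)\ne0
$$
for some $i$. Take $w'=\int_x\tau_i^\circ(x)c(x,y)$.
\end{proof}

\begin{dfn}\label{defH}
Let $I$ be the ideal of $\Ch^*(X_K)$ generated by the image of $\Ch^{>0}(X)$ and by the classes which are numerically trivial over every extension of $K$. Put $H=\Ch^*(X_K)/I$, and let $\lambda\colon\Ch^*(X^2)\to H$ send $c$ to the class of $c^\circ$.
\end{dfn}

By Lemma~\ref{key}, the formula $\langle w,w'\rangle=\deg(ww'\eta)$ defines a bilinear form on $H$.

\begin{lem}\label{basis}
The form $\langle\,,\rangle$ is non-degenerate, and the elements $\lambda(\sigma_i)=\lambda(g_{i0})$ form a basis of $H$. In particular, $H$ has Poincar\'e polynomial $P(U,t)$. Moreover, $H$ is an unstable algebra and $\lambda$ is equivariant.
\end{lem}
\begin{proof}
For $c\in\Ch^*(X^2)$ put $c_1(x,y)=\int_{x'}\pi(x,x')c(x',y)$. Each of $c^\circ$ and $c_1^\circ$ is the image under the correspondence $c$ of a zero-cycle of degree $1$ on $X_K$. Their difference is therefore numerically trivial over every extension of $K$, and $\lambda(c)=\lambda(c_1)$. Substituting $\pi(x,x')=\sum_i\sigma_i(y;x)\tau_i(y;x')$, we get
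$$
c_1(x,y)=\sum_i\sigma_i(y;x)\,r_i(y)\quad\text{with }r_i\in\Ch^*(X).
$$
Hence $\dim H\le N$. On the other hand, Lemma~\ref{key} with $r=\eta$ shows that the $N$ elements $\lambda(\sigma_i)$ are independent modulo the radical of the form. So the radical is zero and these elements form a basis. Setting $x'=y$ in~\eqref{sigma} gives $\lambda(\sigma_i)=\lambda(g_{i0})$.

Now work over $\cO/p$. The class $(\eta\cdot a)\td_a(-\cT_X)$ is the sum of $a_0^{-D}\eta$ and a combination of cycles of dimension less than $D$ defined over $F$. Formula~\eqref{RR} for $X_K\to\Spec K$ and Lemma~\ref{key} yield
$$
\langle w\cdot a,w'\cdot a\rangle=a_0^D\langle w,w'\rangle
$$
for $w,w'\in\Ch^*(X_K)$. Since $a$ acts invertibly, the radical $I$ of the form on $\Ch^*(X_K)$ is stable under the operations $w\mapsto w_R$.
\end{proof}

\begin{prop}\label{hopf}
There exist a coproduct $\Delta$ making $H$ an unstable Hopf algebra and an equivariant graded linear map $\lambda_2\colon\Ch^*(X^3)\to H\otimes H$ such that
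\begin{align*}
\lambda_2\big(c(x_0,x_1)\,z\big)&=(\lambda(c)\otimes1)\,\lambda_2(z),\\
\lambda_2\big(c(x_1,x_2)\big)&=1\otimes\lambda(c),\\
\lambda_2\big(c(x_0,x_2)\big)&=\Delta\lambda(c)
\end{align*}
for all $c\in\Ch^*(X^2)$ and $z\in\Ch^*(X^3)$. The maps $\lambda$ and $\lambda_2$ vanish on the reductions modulo $p$ of torsion classes.
\end{prop}
\begin{proof}
For $z\in\Ch^*(X^3)$ consider the bilinear form $\deg(z^\circ\cdot(u\eta\times v\eta))$ in $u,v\in\Ch^*(X_K)$. Integrating over one factor first, we see that it vanishes if $u$ or $v$ lies in $I$. So it equals $\langle\rho(z),u\otimes v\rangle$ for a unique $\rho(z)\in H\otimes H$. Clearly $\rho(1)=1$ and
\begin{equation}\label{module}
\rho\big(c(x_0,x_1)\,c_1(x_0,x_2)\,z\big)=(\lambda(c)\otimes\lambda(c_1))\,\rho(z).
\end{equation}
The Riemann--Roch argument of Lemma~\ref{basis}, applied to $X_K^2$, gives
$$
\langle\rho(z\cdot a),(u\otimes v)\cdot a\rangle=a_0^{2D}\langle\rho(z),u\otimes v\rangle=\langle\rho(z)\cdot a,(u\otimes v)\cdot a\rangle.
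$$
Thus $\rho$ is equivariant.

We claim that $\rho(c(x_1,x_2))$ depends only on $\lambda(c)$. Put
$$
r_k(x_1)=\int_{x_2}c(x_1,x_2)\,g_{k0}(x_1,x_2)\,\eta(x_2)\in\Ch^*(X).
$$
The image of $r_k$ in $H$ is its component of codimension zero, which is $\langle\lambda(c),\lambda(g_{k0})\rangle$. By~\eqref{cocycle} we obtain
$$
\langle\rho(c(x_1,x_2)),u\otimes\lambda(g_{i0})\rangle=\sum_k\langle u,\lambda(g_{ik})\rangle\,\langle\lambda(c),\lambda(g_{k0})\rangle,
$$
and the claim follows. So there is an equivariant linear map $\nabla\colon H\to H\otimes H$ with $\nabla\lambda(c)=\rho(c(x_1,x_2))$.

Let $h=\lambda(g)\in\mathrm{GL}_N(H)$. We have $g(x_1,x_2)=g(x_0,x_1)^{-1}g(x_0,x_2)$. Hence, by~\eqref{module}, $\nabla$ sends any polynomial in the entries of $h$ to the same polynomial in the entries of $(h^{-1}\otimes1)(1\otimes h)$. The entries of $h$ span $H$. Therefore $\nabla$ is a ring homomorphism, and $h$ identifies $\Spec H$ with a closed subscheme of $\mathrm{GL}_N$ which contains the identity and is stable under $(h_1,h_2)\mapsto h_1^{-1}h_2$. This is a subgroup scheme, and we let $\Delta$ be its coproduct.

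The maps $\iota(u\otimes v)=(u\otimes1)\Delta v$ and $u\otimes v\mapsto(u\otimes1)\nabla v$ are mutually inverse automorphisms of $H\otimes H$. The second is equivariant, hence so are $\iota$ and $\Delta$. The map $\lambda_2=\iota\circ\rho$ satisfies the three required identities. Finally, $\lambda$ and $\rho$ are determined by intersection numbers, so they vanish on torsion classes.
\end{proof}

\section{A relation from algebraic cobordism}

\begin{ntt}[A divided operation]
In this section integral Chow rings are taken modulo torsion. We keep the notation of~\ref{cobordism}. For a Laurent polynomial $f$ in $a_0$ let $[f]$ be the sum of its terms with non-positive powers of $a_0$. For $x\in\Omega^*(Y)$ write $\Psi(x)=\sum_R\psi_R(x)a^R$, where $r_0$ may be negative, and put
$$
\varphi(x)=\sum_{R\ge0}\psi_R(x)^p\,(a')^R.
$$
By~\eqref{frob} and~\eqref{psimodp} we have $[\Psi(x)]\equiv\varphi(x)$ modulo $p$. Hence we can define
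$$
\Theta(x)=\frac{[\Psi(x)]-\varphi(x)}{p}\in\CH^*(Y)\otimes\cO.
$$
This operation commutes with pullbacks. We also use the polynomial
$$
C(u,v)=\frac{(u+v)^p-u^p-v^p}{p}\in uv\,\zz[u,v].
$$
\end{ntt}

\begin{lem}\label{theta}
Let $x,y\in\Omega^*(Y)$ and $z\in\Omega^m(Y)$.
\begin{enumerate}
\item $\Theta(x+y)=\Theta(x)+\Theta(y)-\sum_{R\ge0}C(\psi_R(x),\psi_R(y))(a')^R$.
\item $\Theta(xy)\equiv[\Theta(x)\Psi(y)]$ modulo the ideal generated by $p$ and the $\psi_R(x)$.
\item If $\bar z=0$, then there are $z_i\in\Ch^{m+p^i-1}(Y)$, $i\ge0$, such that
$$
\Theta(z)\equiv\Big[a_0\sum_i\ell_i\,(z_i\cdot a)\Big]\pmod p.
$$
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from the additivity of $\Psi$.

For (2), write $\Psi(x)=\Psi^+(x)+p\Theta(x)$. Then $\Psi^+(x)$ is a polynomial in $a_0$ with constant term $\varphi(x)$. Since $\Psi$ is multiplicative,
$$
[\Psi(xy)]\equiv\varphi(x)\varphi(y)+p\,[\Theta(x)\Psi(y)+\Psi(x)\Theta(y)]\pmod{p^2}.
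$$
The coefficients $\psi_R$ with $r_0<0$ are divisible by $p$. So for $R\ge0$ the class $\psi_R(xy)$ is congruent modulo $p$ to the sum of the products $\psi_{R_1}(x)\psi_{R_2}(y)$ with $R_1+R_2=R$ and $R_1,R_2\ge0$. Raising to the $p$-th power, we see that $\varphi(xy)-\varphi(x)\varphi(y)$ is congruent modulo $p^2$ to $p$ times an element of the ideal generated by the $\psi_R(x)$. This proves (2).

For (3), write $\gamma(\ell(u)+\ell(v))=u+v+pW(u,v)$ and apply $\ell$ to both sides. The derivative of $\ell$ is congruent to $a_0^{-1}$ modulo $p$, so
$$
pW(u,v)\equiv-a_0\sum_i\ell_i\big((u+v)^{p^i}-u^{p^i}-v^{p^i}\big)\pmod{p^2}.
$$
Thus, modulo $p^2$, the element $\Psi(\alpha_{jk})$ is an integer multiple of $pa_0\ell_i$ if $j+k=p^i$, and is zero if $j+k$ is not a power of $p$. Also $\Psi(p)=pa_0\ell_0$. As $z$ is a homogeneous element of the ideal generated by $p$ and the $\alpha_{jk}$, we get
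$$
\Psi(z)\equiv pa_0\sum_i\ell_i\Psi(x_i)\pmod{p^2}
$$
with $x_i\in\Omega^{m+p^i-1}(Y)$. Moreover, $\varphi(z)\equiv0$ modulo $p^2$. Take $z_i=\bar x_i$.
\end{proof}

For $m\ge1$ let $B_m\subset H$ be the subalgebra generated by all $w_R$ with $\deg w<m$. The elements of degree less than $m$ span a subcoalgebra, so $B_m$ is an unstable Hopf subalgebra. Put
$$
H_{(m)}=H\quo B_m.
$$
This unstable Hopf algebra vanishes in degrees $1,\ldots,m-1$. Hence every element $e$ of degree $m$ in it is primitive, and so are all the $e_R$.

\begin{prop}\label{relation}
For every $e\in H_{(m)}$ of degree $m$ there are elements $z_i\in H_{(m)}\otimes H_{(m)}$ of degree $m+p^i-1$, $i\ge0$, such that all coefficients of
$$
\Big[a_0\sum_i\ell_i\,(z_i\cdot a)\Big]-\sum_RC(e_R\otimes1,1\otimes e_R)\,(a')^R
$$
lie in the image of $\bar\Delta$.
\end{prop}
\begin{proof}
In this proof we compose $\lambda$ and $\lambda_2$ with the projections to $H_{(m)}$ and $H_{(m)}\otimes H_{(m)}$. By Lemma~\ref{basis} we have $e=\lambda(c)$, where $c$ is a linear combination of the $g_{i0}$ with $d_i=m$. Identity~\eqref{cocycle} gives an equality in $\Ch^m(X^3)$ of the form
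$$
c(x_0,x_2)=c(x_0,x_1)+c(x_1,x_2)+\sum_ku_k(x_0,x_1)\,v_k(x_1,x_2),
$$
where $u_k$ and $v_k$ have codimensions strictly between $0$ and $m$. In particular, $\lambda(u_k\cdot a)=\lambda(v_k\cdot a)=0$. Choose homogeneous lifts $\tilde c,\tilde u_k,\tilde v_k\in\Omega^*(X^2)$. Then
$$
\tilde c(x_0,x_2)=\tilde c(x_0,x_1)+\tilde c(x_1,x_2)+\sum_k\tilde u_k(x_0,x_1)\,\tilde v_k(x_1,x_2)+z,
$$
where $z\in\Omega^m(X^3)$ and $\bar z=0$.

Apply $\lambda_2\circ\Theta$ to this equality, using Lemma~\ref{theta} and Proposition~\ref{hopf}. The map $\lambda_2$ vanishes on the ideal generated by $p$ and the classes $\psi_R(\tilde u_k)(x_0,x_1)$. This ideal contains the coefficients $\psi_R$ of all summands on the right except the first two. So the only correction term from Lemma~\ref{theta}(1) which survives is the one for these two summands, and it becomes $-\sum_RC(e_R\otimes1,1\otimes e_R)(a')^R$. By Lemma~\ref{theta}(2) the $k$-th product contributes
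$$
\big[\lambda\Theta(\tilde u_k)\otimes\lambda(v_k\cdot a)\big]=0.
$$
We obtain
$$
\bar\Delta\big(\lambda\Theta(\tilde c)\big)=\lambda_2\Theta(z)-\sum_RC(e_R\otimes1,1\otimes e_R)\,(a')^R.
$$
It remains to use Lemma~\ref{theta}(3) and the equivariance of $\lambda_2$.
\end{proof}

\section{Structure of the Hopf algebra}

The rest of the argument is algebraic and uses only Proposition~\ref{relation}.

\begin{prop}\label{tangent}
Let $e\in H_{(m)}$ have degree $m$, and let $\xi$ be a tangent vector of $H_{(m)}$ with $\xi^p=0$ and $\xi(e\cdot a)\ne0$. Then $m=\nu_n$ for some $n\ge1$. Moreover, $\xi$ has degree $d(S)$ for a set $S$ with $|S|=n$ and $0\in S$, and $\xi(e\cdot a)$ is a scalar multiple of $M_S(a)$.
\end{prop}
\begin{proof}
Consider the linear form $\zeta=\xi\otimes\xi^{p-1}$ on $H_{(m)}\otimes H_{(m)}$. It vanishes on the image of $\bar\Delta$, because $\xi^p=0$. For a primitive element $w$ we have
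\begin{equation}\label{zetaC}
\zeta\big(C(w\otimes1,1\otimes w)\big)=\xi(w)\,\xi^{p-1}(w^{p-1})=(p-1)!\,\xi(w)^p=-\xi(w)^p.
\end{equation}

Take $z_i$ as in Proposition~\ref{relation}. Let $b$ be a second series with independent coefficients, and put
$$
\Phi(b,a)=a_0\sum_i(b\circ a^{-1})_i\;\zeta(z_i\cdot a).
$$
This expression is linear in $b$, with coefficients in $\cO/p$. If all the $a_j$ are multiplied by the same scalar, then $(b\circ a^{-1})_i$ is multiplied by its $(-p^i)$-th power. So $\Phi$ is homogeneous in $a$ of degree $1-p^i+(m+p^i-1)=m$.

We claim that $\Phi$ is a polynomial. Invert $b_0$ and put $c=a\circ b^{-1}$. The coefficients of $c$ involve no negative powers of $a_0$, and $c_0=a_0/b_0$. Since $a=c\circ b$, we have
$$
\Phi(b,a)=b_0\,\zeta\Big(\Big(c_0\sum_i(c^{-1})_i\,(z_i\cdot c)\Big)\cdot b\Big).
$$
By Proposition~\ref{relation} for the series $c$, the terms of the inner expression with negative powers of $c_0$ have coefficients in the image of $\bar\Delta$. This image is stable under $b$ and is killed by $\zeta$. The claim follows. For $b=t$ the same proposition and~\eqref{zetaC} give
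\begin{equation}\label{boundary}
\Phi(t,a)|_{a_0=0}=-\sum_R\xi(e_R)^p\,(a')^R=-\xi(e\cdot a').
\end{equation}
In particular, $\Phi\ne0$.

Let $n$ be the least integer with $\nu_n\ge m$. The form $\xi_a(w)=\xi(w\cdot a)$ vanishes in degrees less than $m$, and $\zeta(z\cdot a)=(\xi_a\otimes\xi_a^{p-1})(z)$. So $\zeta(z\cdot a)=0$ if $\deg z<pm$. For $i<n$ we have $\deg z_i=m+(p-1)\nu_i<pm$. As $a^{[i]}\circ a^{-1}=t^{p^i}$, it follows that
$$
\Phi(a^{[i]},a)=a_0\,\zeta(z_i\cdot a)=0\quad\text{for }0\le i<n.
$$
By Lemma~\ref{syzygy} we conclude that $m=\nu_n$, and that $\Phi$ is an $\ff_p$-linear combination of the maximal minors of the matrix with rows $b,a^{[0]},\ldots,a^{[n-1]}$.

For $b=t$ such a minor vanishes unless its set of columns has the form $\{0\}\cup(S+1)$, and in that case it equals $M_{S+1}(a)$. Furthermore,
\begin{equation}\label{minorshift}
M_{S+1}(a)|_{a_0=0}=M_S(a').
\end{equation}
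By~\eqref{boundary}, the polynomial $\xi(e\cdot a)$ is a combination of the $M_S(a)$ with $|S|=n$. All its monomials have weight $\deg\xi$, so just one set $S$ occurs, and $d(S)=\deg\xi$. Finally, $\xi$ kills $p$-th powers, so $\xi(e\cdot a)$ vanishes for $a_0=0$ by~\eqref{frob}. In view of~\eqref{minorshift}, this forces $0\in S$.
\end{proof}

\begin{cor}\label{onemodp}
The space $H^+/(H^+)^2$ is concentrated in degrees congruent to $1$ modulo $p$, and $\xi^p=0$ for every tangent vector $\xi$ of $H$.
\end{cor}
\begin{proof}
First let $\xi\ne0$ be a tangent vector with $\xi^p=0$. We have $B_1=\ff_p$ and $B_m=H$ for large $m$, so there is a largest $m$ with $\xi(B_m^+)=0$. Then $\xi$ is a tangent vector of $H_{(m)}$. The algebra $B_{m+1}$ is generated by $B_m$ and the $w_R$ with $\deg w=m$. Hence $\xi(e\cdot a)\ne0$ for some $e\in H_{(m)}$ of degree $m$. Proposition~\ref{tangent} shows that $\deg\xi\equiv1$ modulo $p$.

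Now suppose that $\xi^p\ne0$ for some tangent vector $\xi$. Since $H$ is finite dimensional, the sequence $\xi^p,\xi^{p^2},\ldots$ has a last non-zero term. Its degree is divisible by $p$, which contradicts the previous paragraph.
\end{proof}

\begin{prop}\label{standard}
Let $e\in H_{(m)}$ be a non-zero element of degree $m$. Then $m=\nu_n$ for some $n\ge1$, and $e=e_{\{0,\ldots,n-1\}}$ for a standard family $(e_S)$ of level $n$ consisting of primitive elements.
\end{prop}
\begin{proof}
The conclusions of Corollary~\ref{onemodp} pass to the quotient $H_{(m)}$. Hence, by~\ref{MM}, a non-zero homogeneous primitive element of $H_{(m)}$ either has degree congruent to $1$ modulo $p$ and is indecomposable, or is a $p$-th power. Accordingly we write
$$
e\cdot a=A_1(a)+A_0(a),
$$
where the coefficients of $A_k$ have degrees congruent to $k$ modulo $p$.

The element $e$ is indecomposable, since $m$ is the lowest positive degree. So $\xi(e)\ne0$ for some tangent vector $\xi$, and $m=\nu_n$ by Proposition~\ref{tangent}. Tangent vectors separate the primitive elements of degree congruent to $1$ modulo $p$. The same proposition therefore shows that $A_1$ is a linear combination of the $M_S$ with $|S|=n$ and $0\in S$. By Lemma~\ref{family}, it remains to express $A_0$ through the $M_S$ with $|S|=n$.

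For $j\ge1$ define a derivation $q_j$ of degree $p^j-1$ by
$$
w\cdot(t+\varepsilon t^{p^j})=w+\varepsilon q_j(w),\qquad\varepsilon^2=0.
$$
It preserves primitive elements and kills $p$-th powers. It sends a primitive element of degree congruent to $1$ to a primitive element of degree divisible by $p$, that is, to a $p$-th power. Hence $q_iq_j$ kills all primitive elements.

We have $a\circ(t+\varepsilon t^{p^j})=a+\varepsilon a_0t^{p^j}$, so $q_j(e\cdot a)=a_0\,\partial_j(e\cdot a)$, where $\partial_j=\partial/\partial a_j$. It follows that $\partial_i\partial_j(e\cdot a)=0$ for all $i,j\ge1$. The total degree of $e\cdot a$ is congruent to $1$ modulo $p$. Thus in each monomial of $e\cdot a$ exactly one exponent is congruent to $1$, and the others are divisible by $p$. The monomial belongs to $A_1$ if and only if this exponent is $r_0$. Consequently, $\partial_jA_1=0$ for $j\ge1$, and
$$
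A_0(a)=\Phi(a',c),\qquad c=(a_0^p,a_1^p,\ldots),
$$
where $\Phi(b,c)$ is linear in $b$ and homogeneous of degree $(m-1)/p=\nu_{n-1}$ in $c$.

Next, $(t+\varepsilon t^{p^{i+1}})\circ a=a+\varepsilon a^{[i+1]}$. The series $a^{[i+1]}$ has no linear term, and $(a^{[i+1]})'=c^{[i]}$. Therefore
$$
q_{i+1}(e)\cdot a=\Phi(c^{[i]},c).
$$
The element $q_{i+1}(e)$ is the $p$-th power of an element of degree $\nu_{n-1}+p^i$. For $0\le i<n-1$ this degree is less than $m$, so $\Phi(c^{[i]},c)=0$.

Apply Lemma~\ref{syzygy}, with $n-1$ in place of $n$, to the coordinates of $\Phi$ in a basis of $H_{(m)}$. It shows that $A_0$ is a linear combination of the maximal minors of the matrix with rows $a',c^{[0]},\ldots,c^{[n-2]}$. This matrix consists of the first $n$ rows of $M(a)$ with the column $0$ removed. Its maximal minors are the $M_S(a)$ with $0\notin S$, as required.
\end{proof}

\begin{thm}[Structure theorem]\label{main}
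Let $H$ be the Hopf algebra of a generically split upper motive. For $n\ge0$ let $H_n$ be the smallest unstable subalgebra of $H$ containing all elements of degree at most $\nu_n$. Then
$$
\ff_p=H_0\subset H_1\subset H_2\subset\dots
$$
is an exhaustive filtration of $H$ by Hopf subalgebras, and for every $n\ge1$ the algebra $H_n\quo H_{n-1}$ is generated by finitely many standard families of level $n$ consisting of primitive elements.

In particular, $H$ is generated as an unstable algebra by its elements of degrees $\nu_1,\nu_2,\ldots$
\end{thm}
\begin{proof}
By definition $H_n=B_{\nu_n+1}$. Suppose that $m$ is not one of the numbers $\nu_n$. Then $H_{(m)}$ vanishes in degree $m$ by Proposition~\ref{standard}. So every element of $H$ of degree $m$ lies in $B_m^+H$, and hence in $B_m$. Thus $B_{m+1}=B_m$. This proves the last assertion and shows that $B_{\nu_n}=H_{n-1}$.

Now let $m=\nu_n$. Since $H$ is free over $H_n$, the algebra $H_n\quo H_{n-1}$ embeds in $H_{(m)}$. Its image is generated by the $e_R$, where $e$ runs over a basis of the component of degree $m$. By Proposition~\ref{standard}, for each such $e$ the elements $e_R$ span the same space as a standard family of level $n$ of primitive elements.
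\end{proof}

\section{Applications to Chow motives: generalities}

\begin{proof}[Proof of Theorem~\ref{poincare}]
Let $V_n$ be the span of the standard families which generate $H_n\quo H_{n-1}$. For $|S|=n$ let $\mu(S)$ be the dimension of its component of degree $d(S)$. This component is spanned by the members $e_S$ of the families.

By~\eqref{shift} the space $V_n$ is closed under $p$-th powers, so the Poincar\'e polynomial of the layer is given by~\eqref{PBW}. Multiplying over all $n$ and using Lemma~\ref{basis}, we obtain the product formula. If $S\to S'$, then by~\eqref{shift} a reduced power maps the component of $V_n$ of degree $d(S)$ onto the component of degree $d(S')$. Hence $\mu(S)\ge\mu(S')$.
\end{proof}

Thus the rank of $U$ is $p^k$ with $k=\sum_S\mu(S)$. We call the numbers $d(S)$, counted with multiplicities $\mu(S)$, the \emph{degrees} of $U$. They can be read off from $P(U,t)$, starting with the smallest one.

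\begin{cor}
If $U$ has rank $p$, then its only degree is $\nu_n$ for some $n\ge1$, and $D=p^n-1$. If $U$ has rank $p^2$, then its degrees are either $\nu_n,\nu_k$ with $n,k\ge1$, or $\nu_n,\ \nu_n+p^n-p^{n-1}$ with $n\ge1$.
\end{cor}
\begin{proof}
Every set $S$ with $n$ elements is the end of a chain of arrows starting at $\{0,\ldots,n-1\}$. If $\mu(S)>0$, then $\mu$ is positive along the whole chain. The only arrow starting at $\{0,\ldots,n-1\}$ replaces $n-1$ with $n$.
\end{proof}

\begin{example}
Let $p=2$. The degrees $2^n-1$ and $3\cdot2^{n-1}-1$ occur for the maximal orthogonal Grassmannians of anisotropic forms of dimension $3\cdot2^n$ in $I^{n+1}(F)$; see \cite{LSZ26}. On the other hand, no generically split upper motive has Poincar\'e polynomial $(1+t^3)(1+t^9)$. Indeed, because of the arrow $\{0,2\}\to\{0,3\}$, the degree $9$ requires the degree $5$.
\end{example}

\begin{cor}\label{test}
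Let $L/F$ be a field extension. The variety $X_L$ has a zero-cycle of degree prime to $p$ if and only if, for every $i$ with $d_i\in\{\nu_1,\nu_2,\ldots\}$, the class $\sigma_i^\circ$ lies in the image of $\Ch^*(X_L)\to\Ch^*(X_{L(X)})$.
\end{cor}
\begin{proof}
Let $z\in\Ch_0(X_L)$ have degree $1$. Restricting $x'$ in~\eqref{sigma} to the generic point, we see that $\sigma_i^\circ$ is the image of $\int_xz(x)\sigma_i(x;y)$.

Conversely, by~\ref{nilp} the motive $U_L$ has an indecomposable upper summand $U'$, which is again generically split. Let $H'$ be its Hopf algebra. Definition~\ref{defH} gives a homomorphism $H\to H'$ of unstable algebras. It is surjective by Lemma~\ref{basis}, as $U'$ is a summand of $U_L$. By assumption it vanishes in the degrees $\nu_n$, $n\ge1$. Theorem~\ref{main} implies that $H'=\ff_p$. So $U'$ has rank one, and the cycle $\eta$ associated with $U'$ is a zero-cycle on $X_L$ of degree $1$ modulo $p$.
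\end{proof}

\section{Applications to Chow motives: twisted flag varieties}

Let $G$ be a split semisimple group over $F$, let $E$ be a $G$-torsor, and take $X=E/B$ and $U=R_p(E)$. The variety $X_K$ is cellular, so it has no non-zero numerically trivial classes. Thus $H$ is the quotient of $\Ch^*(G/B)$ by the ideal generated by the rational classes of positive codimension. By \cite[Lemma~5.3]{PS21} this is the algebra underlying the $J$-invariant of $E$, and for a generic torsor it is $\Ch^*(G)$ \cite[Example~4.7]{PS21}. The results above give the following statement, uniformly in $G$.

\begin{cor}
The ring $\Ch^*(G)$ is generated in degrees of the form $1+p^{s_1}+\dots+p^{s_k}$ with $k\ge0$ and $0<s_1<\dots<s_k$. As an unstable algebra it is generated in the degrees $(p^n-1)/(p-1)$. The $J$-invariant of every $G$-torsor satisfies the inequalities of Theorem~\ref{poincare}.\qed
\end{cor}

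\begin{example}
For $G=\E_8$ and $p=2$ the ring $\Ch^*(G)$ has generators of degrees $3,5,9,15$ and of heights $8,4,2,2$ \cite{Kac85}. The degrees $3,5,6,9,10,12$ form the layer of level $2$, and the degree $15$ forms the layer of level $4$. The arrows between the corresponding two-element sets are
$$
3\to5,\quad5\to6,\quad5\to9,\quad6\to10,\quad9\to10,\quad10\to12.
$$
For a torsor with $J$-invariant $(j_1,j_2,j_3,j_4)$ they translate into
$$
j_1\ge j_2\ge j_3,\qquad j_1\le j_2+1,\qquad j_2\le j_3+1.
$$
In \cite{PSZ08} these inequalities were obtained from the explicit Steenrod action on $\Ch^*(\E_8)$.

For $p=3$ the degrees of $\E_8$ are $4$ and $10$, corresponding to $\{0,1\}\to\{0,2\}$. For $p=5$ the only degree is $6$, corresponding to $\{0,1\}$.
\end{example}

\begin{example}
For a generic $\mathrm{SO}_{2k+1}$-torsor and $p=2$ the degrees are $1,2,\ldots,k$. So at the prime $2$ every set $S$ occurs in Theorem~\ref{poincare}, and the number of non-trivial layers in Theorem~\ref{main} is unbounded.
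\end{example}

\begin{thebibliography}{HRW98}

\bibitem[Br03]{Br03} P.~Brosnan, \emph{Steenrod operations in Chow theory}, Trans. Amer. Math. Soc. \textbf{355} (2003), 1869--1903.

\bibitem[Bw61]{Bw61} W.~Browder, \emph{Torsion in $H$-spaces}, Ann. of Math. \textbf{74} (1961), 24--51.

\bibitem[Ei95]{Ei95} D.~Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Grad. Texts in Math. \textbf{150}, Springer, 1995.

\bibitem[GPS16]{GPS16} S.~Garibaldi, V.~Petrov, N.~Semenov, \emph{Shells of twisted flag varieties and the Rost invariant}, Duke Math. J. \textbf{165} (2016), 285--339.

\bibitem[HRW98]{HRW98} M.~Hopkins, D.~Ravenel, W.~S.~Wilson, \emph{Morava Hopf algebras and spaces $K(n)$ equivalent to finite Postnikov systems}, in: Stable and unstable homotopy, Fields Inst. Commun. \textbf{19}, Amer. Math. Soc., 1998.

\bibitem[IV00]{IV00} O.~Izhboldin, A.~Vishik, \emph{Quadratic forms with absolutely maximal splitting}, Contemp. Math. \textbf{272} (2000), 103--125.

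\bibitem[Kac85]{Kac85} V.~Kac, \emph{Torsion in cohomology of compact Lie groups and Chow rings of reductive algebraic groups}, Invent. Math. \textbf{80} (1985), 69--79.

\bibitem[Kan76]{Kan76} R.~Kane, \emph{The module of indecomposables for finite $H$-spaces}, Trans. Amer. Math. Soc. \textbf{222} (1976), 303--318.

\bibitem[Ka13]{Ka13} N.~Karpenko, \emph{Upper motives of algebraic groups and incompressibility of Severi--Brauer varieties}, J. Reine Angew. Math. \textbf{677} (2013), 179--198.

\bibitem[KM13]{KM13} N.~Karpenko, A.~Merkurjev, \emph{On standard norm varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013), 175--214.

\bibitem[LSZ26]{LSZ26} A.~Lavrenov, P.~Sechin, M.~Zhykhovich, \emph{On the quadratic forms from $I^n$ and virtual Pfister neighbours, and their $J$-invariant}, arXiv:2612.37136.

\bibitem[LM07]{LM07} M.~Levine, F.~Morel, \emph{Algebraic cobordism}, Springer, 2007.

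\bibitem[Li76]{Li76} J.~P.~Lin, \emph{Torsion in $H$-spaces I, II}, Ann. of Math. \textbf{103} (1976), 457--487; \textbf{107} (1978), 41--88.

\bibitem[Me03]{Me03} A.~Merkurjev, \emph{Steenrod operations and degree formulas}, J. Reine Angew. Math. \textbf{565} (2003), 13--26.

\bibitem[Mi58]{Mi58} J.~Milnor, \emph{The Steenrod algebra and its dual}, Ann. of Math. \textbf{67} (1958), 150--171.

\bibitem[MM65]{MM65} J.~Milnor, J.~Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. \textbf{81} (1965), 211--264.

\bibitem[Pa04]{Pa04} I.~Panin, \emph{Riemann--Roch theorems for oriented cohomology}, in: Axiomatic, enriched and motivic homotopy theory, Kluwer, 2004, 261--333.

\bibitem[PS21]{PS21} V.~Petrov, N.~Semenov, \emph{Hopf-theoretic approach to motives of twisted flag varieties}, Compos. Math. \textbf{157} (2021), 963--996.

\bibitem[PSZ08]{PSZ08} V.~Petrov, N.~Semenov, K.~Zainoulline, \emph{$J$-invariant of linear algebraic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008), 1023--1053.

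\bibitem[Ro06]{Ro06} M.~Rost, \emph{On the basic correspondence of a splitting variety}, notes, 2006, available on the author's web page.

\bibitem[Se16]{Se16} N.~Semenov, \emph{Motivic construction of cohomological invariants}, Comment. Math. Helv. \textbf{91} (2016), 163--202.

\bibitem[Ta97]{Ta97} H.~Tamanoi, \emph{The image of the BP Thom map for Eilenberg--MacLane spaces}, Trans. Amer. Math. Soc. \textbf{349} (1997), 1209--1237.

\bibitem[Vi05]{Vi05} A.~Vishik, \emph{On the Chow groups of quadratic Grassmannians}, Doc. Math. \textbf{10} (2005), 111--130.

\bibitem[Vi16]{Vi16} A.~Vishik, \emph{Symmetric operations for all primes and Steenrod operations in algebraic cobordism}, Compos. Math. \textbf{152} (2016), 1052--1070.

\bibitem[VZ08]{VZ08} A.~Vishik, K.~Zainoulline, \emph{Motivic splitting lemma}, Doc. Math. \textbf{13} (2008), 81--96.

\bibitem[Vo03]{Vo03} V.~Voevodsky, \emph{Reduced power operations in motivic cohomology}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{98} (2003), 1--57.

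\bibitem[Vo11]{Vo11} V.~Voevodsky, \emph{On motivic cohomology with $\zz/l$-coefficients}, Ann. of Math. \textbf{174} (2011), 401--438.

\bibitem[Za71]{Za71} A.~Zabrodsky, \emph{Secondary operations in the cohomology of $H$-spaces}, Illinois J. Math. \textbf{15} (1971), 648--655.

\end{thebibliography}

\end{document}
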